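# Absolutely continuous spectrum over arbitrary dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila asked whether some natural condition on the underlying dynamics prevents an ergodic Schrödinger operator on $\ell^2(\mathbb Z)$ from having absolutely continuous spectrum. We show that none does. Every aperiodic system, Bernoulli shifts included, is isomorphic to the process given by an arbitrarily small continuous potential whose spectrum is purely absolutely continuous on a prescribed interval. We also construct Lipschitz examples over every subshift without a fixed point, and $C^\infty$ examples over every irrational skew-shift.

## 1. Introduction

Let $T$ be a homeomorphism of a compact metric space $X$, and let $f\in C(X,\mathbb R)$. Consider
$$(H_xu)_n=u_{n+1}+u_{n-1}+V_x(n)u_n,\qquad V_x(n)=f(T^nx).$$

Call a bounded real potential $V$ **transparent** on an open interval $I$ if, for every $E\in I$, all solutions of
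$$u_{n+1}+u_{n-1}+V(n)u_n=Eu_n\tag{1}$$
are bounded on $\mathbb Z$. By subordinacy theory [G, KP, S], the spectrum then contains $I$ and is purely absolutely continuous (a.c.) there. The Lyapunov exponent vanishes on $I$.

### Previous results

**General dynamics.** The Kotani–Last conjecture asserted that a.c. spectrum forces almost periodicity. Avila [A] disproved it with a specially constructed weakly mixing system. Other counterexamples are due to Volberg–Yuditskii [VY] for Jacobi matrices, and to Damanik–Yuditskii [DY] and You–Zhou [YZ] in the continuum.

In the introduction of [A], Avila asks "whether there is some natural condition (stronger than lack of almost periodicity) on the dynamics that would prevent the existence of ac spectrum". His example shows that weak mixing is not such a condition. For a smooth mixing system, Fayad and Qu [FQ] obtained continuous spectrum. I know of no earlier discrete Schrödinger operator with a.c. spectrum whose potential is nontrivially mixing or has positive entropy.

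**Hyperbolic dynamics.** Avila, Damanik and Zhang [ADZ, Theorem 1.1] consider a subshift of finite type with a fully supported ergodic measure having local product structure. They prove that if $T$ *has a fixed point* and $f$ is Hölder and nonconstant, then the Lyapunov exponent vanishes only on a discrete set.

**The skew-shift.** Let $T(x,y)=(x+\alpha,y+x)$ on $\mathbb R^2/\mathbb Z^2$. For every sufficiently regular $f$ that depends on $y$, pure point spectrum and an almost everywhere positive Lyapunov exponent have been expected; see [ABD, §1.2] and [D]. The known exceptional behavior includes Cantor spectrum for generic continuous $f$ [ABD], and analytic examples whose exponent vanishes at some energy [Bj]. Neither gives a.c. spectrum.

### New results

**Theorem A.** *Let $T$ be any homeomorphism of a compact metric space $X$. Let $\mu$ be an invariant probability measure for which the periodic points form a null set. Let $I$ be an open interval with closure in $(0,2)$, and let $\varepsilon>0$. Then there is $f\in C(X,\mathbb R)$ with $\|f\|_\infty<\varepsilon$ such that*

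1. *$V_x$ is transparent on $I$ for every $x\in X$;*
2. *$x\mapsto V_x$ is injective on a Borel set of full $\mu$-measure.*

The potential process is therefore isomorphic to $(X,\mu,T)$. Every aperiodic automorphism of a standard probability space has such a topological model. So Avila's question has a negative answer, for topological and for measure-theoretic conditions alike. This is consistent with Kotani's theorem, because a real-valued process can be determined by its past and still have positive entropy.

By [ADZ], $f$ cannot in general be Hölder. The next two theorems give regular examples. On a subshift we use the metric $e^{-N}$, where $N$ is the smallest $|n|$ at which two sequences differ.

**Theorem B.** *Let $(X,T)$ be a subshift without fixed points. There are a nonconstant Lipschitz function $f$ and an open interval on which every $V_x$ is transparent.*

The fixed point hypothesis in [ADZ] is thus necessary, and the two results give a dichotomy.

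**Corollary.** *Consider a mixing subshift of finite type with the equilibrium state of a Hölder function. Some nonconstant Hölder $f$ has nonempty almost sure a.c. spectrum if and only if $T$ has no fixed point.*

In particular, a.c. spectrum is compatible with exponential decay of correlations.

**Theorem C.** *Let $\alpha$ be any irrational number and let $\varepsilon>0$.*

*(a) Over the skew-shift there is $f\in C^\infty$, of Gevrey class $2$, with $\|f\|_\infty<\varepsilon$, such that all $V_{(x,y)}$ are transparent on a common open interval. For each $x$, the map $y\mapsto V_{(x,y)}$ is injective.*

*(b) Over the rotation by $\alpha$ there is a nonconstant real-analytic $f$ with $\|f\|_\infty<\varepsilon$ such that all $V_x$ are transparent on a common open interval.*

Part (a) disproves the skew-shift expectation in the smooth category. Part (b) is a by-product. It shows that the conjecture of Cantor spectrum for all nonconstant analytic potentials, raised in [GJY1], fails at every irrational frequency. According to [GJY2], Argentieri and Avila have already announced analytic potentials whose spectra contain intervals. I have not seen their construction and claim no priority for that phenomenon.

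Nothing is claimed about the spectral type outside the transparent interval, or about analytic skew-shift potentials.

### The method

The starting point is the approach of Hur, McBride and Remling [HMR] to Marchenko's parametrization. If an operator is reflectionless on an interval, its two Weyl functions glue to a single holomorphic function. After a conformal change of variable, the Riccati equation for this function becomes a recursion for its coefficients.

We run this backwards. We take the glued function as the unknown, solve for half of its coefficients from the right and half from the left, and adjust the potential so that the halves match. Section 2 does this with smooth functions on a circle and proves Theorem A. Sections 3–5, which are independent of Section 2, do it with holomorphic functions of the Joukowski variable and prove Theorems B and C.

Several auxiliary ideas are borrowed. Section 2 uses counterterms in the style of Moser and Herman. Its linearization corresponds to the prediction of Izrailev and Krokhin [IK] that band-limited disorder does not localize to leading order. Section 3 uses the classical ground-state transformation to a Stieltjes string.

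## 2. Proof of Theorem A

Let $B=C(X,\mathbb C)$ and $Ug=g\circ T$. Let $\mathcal F=C^\infty(\mathbb R/2\pi\mathbb Z;B)$, with norms
$$\|g\|_r=\max_{s\le r}\,\sup_{t,x}|\partial_t^sg|.$$
Fourier coefficients in $t$ are written $\hat g(l)\in B$. A subscript $\mathbb R$ denotes the real-valued elements of a space.

### 2.1. A linear gluing lemma

For $\varphi\in\mathcal F_{\mathbb R}$ put
$$Wg=e^{i(t+\varphi)}Ug,\qquad R_\varphi g=\sum_{k\in\mathbb Z}\widehat{W^kg}(0).$$

**Lemma 1.** *Suppose that $\|\varphi\|_6$ is sufficiently small.*

*(a) $\|R_\varphi g\|\le C\|g\|_2$. Moreover, $R_\varphi\to R_0$ in the corresponding operator norm as $\|\varphi\|_6\to0$.*

*(b) For $g\in\mathcal F$, the equation $(W-1)y=g$ has a solution $y\in\mathcal F$ if and only if $R_\varphi g=0$. The solution is unique, and*
$$\|y\|_r\le C_r\big(\|g\|_{r+3}+\|\varphi\|_{r+4}\|g\|_0\big).$$

*Proof.* We have $W^kg=e^{i(kt+\Phi_k)}U^kg$, where $\Phi_k$ is real and $\|\Phi_k\|_r\le|k|\|\varphi\|_r$. We claim that for $|k-l|\ge|k|/2$,
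$$\|\widehat{W^kg}(l)\|\le \frac{C_N\big(\|g\|_N+\|\varphi\|_{N+1}\|g\|_0\big)}{(1+|k|+|l|)^{N}}.\tag{2}$$
We may assume $(k,l)\ne(0,0)$. Then $|k-l|\ge(|k|+|l|)/5$. The derivative of the phase is $(k-l)a$, where $a=1+\Phi_k'/(k-l)$ lies in $[\frac12,\frac32]$ and $\|a-1\|_N\le2\|\varphi\|_{N+1}$. Integrating by parts $N$ times and using the interpolation inequalities for $C^r$ norms gives (2).

Taking $l=0$ and $N=2$ proves the bound in (a), with uniformly small tails. Each individual term converges in operator norm as $\varphi\to0$. This proves (a).

By (2), $W^ky\to0$ coefficientwise as $|k|\to\infty$, for every $y\in\mathcal F$. This gives uniqueness in (b) and, by telescoping, the necessity of $R_\varphi g=0$.

For sufficiency, consider formal Fourier series $S$ with
$$|S|_*:=\sup_l\frac{\|\hat S(l)\|}{1+|l|}<\infty .$$
The operator $W$ acts on them and commutes with $|\cdot|_*$-bounded coefficientwise limits. For $g$ of class $C^2$, define $\mathcal Sg=\sum_{k\in\mathbb Z}W^kg$ coefficientwise. Using (2) for $|k|\ge2|l|$ and the bound $\|g\|_0$ for the other terms, we get
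$$|\mathcal Sg|_*\le C\|g\|_2,\qquad W\mathcal Sg=\mathcal Sg.\tag{3}$$

Suppose $R_\varphi g=0$ and put $S=\mathcal Sg$. We show that $S=0$. Since $\hat S(0)=0$, we can write $S=S_++S_-$, with frequencies $\ge1$ and $\le-1$ respectively. Set
$$h=(1-W)S_+=-(1-W)S_-.$$
For $l\le0$ we have $\hat h(l)=-\widehat{WS_+}(l)$, and for $l\ge1$ we have $\hat h(l)=\widehat{WS_-}(l)$. Up to sign, both are sums of terms $\widehat{e^{i\varphi}}(l-1-m)\,U\hat S(m)$ with $m\neq0$ and $|l-1-m|\ge(|l|+|m|)/2$. For $j\ne0$ we have $\|\widehat{e^{i\varphi}}(j)\|\le C\|\varphi\|_6|j|^{-6}$. Therefore
$$\|\hat h(l)\|\le C\|\varphi\|_6|S|_*(1+|l|)^{-4},\qquad\text{so}\qquad \|h\|_2\le C\|\varphi\|_6|S|_*.\tag{4}$$

Telescoping and $WS=S$ give
$$\sum_{k=-n}^{n-1}W^kh=S-W^{-n}S_--W^nS_+ .$$
The last two terms tend to zero coefficientwise. Indeed, $W^nS_+=(W^n1)\,U^nS_+$. For $n\ge2|l|$, estimate (2) applied to the function $1$ gives
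$$\|\widehat{W^nS_+}(l)\|\le C|S|_*\sum_{m\ge1}\frac{1+m}{(n+m)^{3}}\longrightarrow0.$$
The term $W^{-n}S_-$ is symmetric. Hence $S=\mathcal Sh$. By (3) and (4), $|S|_*\le C\|\varphi\|_6|S|_*$, and so $S=0$.

The forward and backward solutions therefore coincide:
$$y:=-\sum_{k\ge0}W^kg=\sum_{k<0}W^kg,\qquad (W-1)y=g.$$
Estimate $\hat y(l)$ by the first series if $l\le0$ and by the second if $l>0$. Then (2) applies to every term, and $N=r+3$ gives the stated bound. ∎

### 2.2. The nonlinear equation

Write the elements of $\mathfrak{su}(1,1)$ as
$$Z(a,b)=\begin{pmatrix}-ia/2&b\\ \bar b&ia/2\end{pmatrix},\qquad a\in\mathbb R,\ b\in\mathbb C.$$
Put $D(t)=e^{Z(t,0)}$ and $Q(z)=e^{Z(0,z)}$. Then $D(t)^{-1}Z(a,b)D(t)=Z(a,e^{it}b)$.

Let $E=2\cos(t/2)$ with $0<t<\pi$. The closure of $I$ corresponds to a compact interval $J\subset(0,\pi)$. Introduce coordinates by
$$u_n=\alpha_n+\beta_n,\qquad u_{n-1}=e^{it/2}\alpha_n+e^{-it/2}\beta_n.$$
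Since $Z(2v,-iv)^2=0$, direct substitution turns (1) into
$$\binom{\alpha_{n+1}}{\beta_{n+1}}=D(t)\,e^{Z(2v,-iv)}\binom{\alpha_n}{\beta_n},\qquad v=\frac{V(n)}{2\sin(t/2)}.\tag{5}$$

For a smooth scalar function $\zeta$ on the circle and $c\in B$, define
$$\zeta[U]c=R_0(\zeta c)=\sum_k\hat\zeta(-k)U^kc.$$
The map $\zeta\mapsto\zeta[U]$ is multiplicative. Also $\overline{\zeta[U]c}=\zeta^*[U]\bar c$, where $\zeta^*(t)=\overline{\zeta(-t)}$.

Choose real $\chi,\chi_1\in C_c^\infty(0,\pi)$ with $\chi=1$ on $J$ and $\chi_1=1$ on $\operatorname{supp}\chi$. Define smooth functions on the circle by
$$\gamma=\frac{\chi}{2\sin(t/2)},\qquad \xi=2i\sin(t/2)\,\chi_1 .$$
They satisfy $-i\gamma\xi=\chi$ and $\gamma\xi^*=0$. For $c\in B$ and $w\in B_{\mathbb R}$ put
$$f=w+2\operatorname{Re}\xi[U]c,\qquad Y(c,w)=Z\big(2\gamma f,\,-i\gamma f+(1-\chi)c\big).\tag{6}$$
For $t\in J$, the matrix $D(t)e^{Y}$ is exactly the Schrödinger cocycle (5) of $f$.

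Let $K_0c$ be the upper right entry of $Y(c,0)$. Our choices give
$$R_0K_0c=(-i\gamma\xi)[U]c+(-i\gamma\xi^*)[U]\bar c+(1-\chi)[U]c=c.\tag{7}$$

**Proposition 2.** *For every sufficiently small $w\in B_{\mathbb R}$ there are $z\in\mathcal F$, $\varphi\in\mathcal F_{\mathbb R}$ and $c\in B$ such that*
$$D(t)e^{Y(c,w)}=Q(Uz)\,D(t+\varphi)\,Q(z)^{-1}.\tag{8}$$
*Moreover, $c\to0$ as $w\to0$.*

*Proof.* We use the Nash–Moser theorem in the following form [H, Theorems II.3.1.1 and III.1.1.1].

> Let $\Psi$ be a smooth tame map from an open subset of a tame Fréchet space to a tame Fréchet space. Suppose that every derivative $\Psi'(p)$ is invertible, and that $(p,b)\mapsto\Psi'(p)^{-1}b$ is continuous and satisfies tame estimates. Then $\Psi$ is a local homeomorphism.

Banach spaces are tame. So is $\mathcal F$: a Littlewood–Paley decomposition in $t$ makes it a tame direct summand of the space of exponentially decreasing sequences in $C(\mathbb R/2\pi\mathbb Z;B)$. The same holds for $\mathcal F_{\mathbb R}$. We regard all spaces as real.

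Near the origin of $\mathcal F\times\mathcal F_{\mathbb R}\times B\times B_{\mathbb R}$, define
$$G=Q(e^{it}Uz)D(\varphi)Q(z)^{-1},\qquad F=e^{-Y(c,w)}G,\qquad \Psi(z,\varphi,c,w)=(\log F,\,w).$$
Via $Z$, the target space is $\mathcal F_{\mathbb R}\times\mathcal F\times B_{\mathbb R}$. The map $\Psi$ is composed of tame linear maps and pointwise real-analytic maps, so it is smooth tame. (The usual composition estimates in $t$ are uniform in $x$.) We have $\Psi(0)=0$, and (8) is the equation $\log F=0$.

Denote variations by dots, and write $Q(z)^{-1}\dot Q=Z(\nu,y)$. Both $\nu$ and $y$ are pointwise real-linear functions of $\dot z$, with coefficients real-analytic in $z$. At $z=0$ we have $y=\dot z$, so $y$ can replace $\dot z$ as an unknown. The product rule gives
$$Q(z)^{-1}F^{-1}\dot F\,Q(z)=Z\big(\dot\varphi+U\nu-\nu,\ (W-1)y\big)-\mathcal M\,Y(\dot c,\dot w),$$
where
$$\mathcal M\dot Y=(GQ(z))^{-1}\,\big(d\exp_Y(\dot Y)\,e^{-Y}\big)\,GQ(z).$$
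Here $\mathcal M$ is a pointwise linear map of $\mathfrak{su}(1,1)$. It depends real-analytically on $(z,e^{it}Uz,\varphi,Y)$ and is the identity at the origin.

Write $\mathcal MY(\dot c,0)=Z(K'\dot c,K\dot c)$. Since $\dot w$ is prescribed, inverting $\Psi'$ amounts to solving
$$(W-1)y-K\dot c=b,\qquad \dot\varphi+U\nu-\nu-K'\dot c=a.\tag{9}$$
The pair $(a,b)$ is obtained from the prescribed variation by pointwise linear maps with coefficients of the same kind.

As the base point $p=(z,\varphi,c,w)$ tends to $0$ in $\|\cdot\|_6$, we have $K\to K_0$ as operators from $B$ to $C^2$. By (7) and Lemma 1(a), $R_\varphi K$ is invertible on $B$ for small $p$, with inverse of norm at most $2$. By Lemma 1(b), the first equation in (9) is solvable precisely when
$$\dot c=-(R_\varphi K)^{-1}R_\varphi b,$$
and it then determines $y$. The second equation determines $\dot\varphi$. Thus $\Psi'(p)$ is invertible, and Lemma 1 gives
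$$\|\Psi'(p)^{-1}e\|_r\le C_r\big(\|e\|_{r+3}+\|p\|_{r+4}\|e\|_2\big).$$
Continuity of the inverse follows from this estimate and the identity
$$\Psi'(p)^{-1}-\Psi'(\tilde p)^{-1}=\Psi'(p)^{-1}\big(\Psi'(\tilde p)-\Psi'(p)\big)\Psi'(\tilde p)^{-1}.$$
The Nash–Moser theorem applies, and we take $\Psi^{-1}(0,w)$. ∎

By (8), all products of the cocycle (5) are bounded for $t\in J$. So the function $f$ in (6) satisfies part 1 of Theorem A, and $\|f\|_\infty<\varepsilon$ if $w$ is small.

### 2.3. Injectivity

Choose an even smooth $\zeta\ge0$, not identically zero, that vanishes on $\operatorname{supp}\xi$. Write $L=\zeta[U]=\sum_n\kappa_nU^n$. The $\kappa_n$ are real and summable, and $\kappa_0>\max_{n\ne0}|\kappa_n|$. Since $\zeta\xi=\zeta\xi^*=0$, we have
$$\sum_n\kappa_nV_x(n)=Lf(x)=Lw(x).$$
The following lemma therefore completes the proof of Theorem A.

**Lemma 3.** *For a residual set of $w\in B_{\mathbb R}$, the function $Lw$ is injective on a Borel set of full measure.*

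*Proof.* Remove from $X$ the periodic points and the boundaries of a countable base of balls with $\mu$-null boundaries. What remains is zero-dimensional and has full measure. It contains an increasing sequence of compact sets whose measures tend to $1$. It suffices to show that $Lw$ is generically injective on each such compact set $\Gamma$.

Fix $M$ such that
$$\theta:=\max_{n\ne0}|\kappa_n|+\sum_{|n|>M}|\kappa_n|<\kappa_0 .$$
Two distinct points of $\Gamma$ have disjoint open neighborhoods $O_1,O_2\subset X$ with $T^nO_i\cap O_i=\emptyset$ for $0<|n|\le2M$. They also have neighborhoods $\Gamma_i\subset O_i$ that are relatively clopen in $\Gamma$. Put $\Gamma'=\Gamma_1\cup\Gamma_2$.

Any $g\in C(\Gamma',\mathbb R)$ extends to a function $w$ of the same norm that vanishes outside $O_1\cup O_2$. For $x\in\Gamma'$, at most one $n$ with $0<|n|\le M$ has $T^nx\in O_1\cup O_2$. Hence
$$\|Lw|_{\Gamma'}-\kappa_0g\|\le\theta\|g\|.$$
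By iteration, $w\mapsto Lw|_{\Gamma'}$ maps onto $C(\Gamma',\mathbb R)$. It is therefore an open map.

The functions $g$ with $g(\Gamma_1)\cap g(\Gamma_2)=\emptyset$ form an open set. This set is dense, because locally constant functions are dense. Its preimage in $B_{\mathbb R}$ is thus open and dense. Countably many of the products $\Gamma_1\times\Gamma_2$ cover the complement of the diagonal in $\Gamma\times\Gamma$, and the lemma follows. ∎

## 3. Gluing on an annulus

The cutoffs in Section 2 introduce dependence on distant parts of the orbit that does not decay exponentially. We now give a construction without cutoffs.

### 3.1. Strings

Let $\psi_n>0$ be bounded above and away from zero, and let $a_0,a_1>0$. Set
$$V(n)=2-\frac{\psi_{n+1}+\psi_{n-1}}{\psi_n},\qquad \ell_{2n}=a_0\psi_n^2,\qquad \ell_{2n+1}=\frac{a_1}{\psi_n\psi_{n+1}}.\tag{10}$$
For $k\neq0$, put
$$E=2+a_0a_1k^2,\qquad u_n=\psi_ny_n,\qquad J_n=\frac{\psi_n\psi_{n+1}(y_{n+1}-y_n)}{a_1k}.$$
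Then (1) becomes
$$J_n=J_{n-1}+k\ell_{2n}y_n,\qquad y_{n+1}=y_n+k\ell_{2n+1}J_n.\tag{11}$$
We view (11) as a sequence of steps, indexed by $i\in\mathbb Z$, acting on a pair $(y,J)$. An even step adds $k\ell_iy$ to $J$. An odd step adds $k\ell_iJ$ to $y$.

Partition the index set $\mathbb Z$ into consecutive nonempty finite intervals $C_j$, $j\in\mathbb Z$, called *cells*. An index $i\in C_j$ is *major* if $i\equiv j\pmod2$, and *minor* otherwise. Let $m_j$ be the sum of $\ell_i$ over the major indices of $C_j$.

The $\ell_i$ will depend on a complex control sequence $p=(p_j)$. Let $\mathcal B_j$ be the open unit ball of the Banach space with norm $\sup_i10^{1-|i-j|}|p_i|$. Call the system **$\eta$-admissible** if, for every $j$, the functions $\ell_i(p)$ with $i\in C_j$ are holomorphic on $\mathcal B_j$ and satisfy there
$$\sum_{i\in C_j}|\ell_i|\le5,\qquad\sum_{i\in C_j\text{ minor}}|\ell_i|\le\eta,\qquad|m_j-e^{p_j}|\le\eta.\tag{12}$$

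**Proposition 4.** *There are absolute constants $\eta_0,C>0$ with the following property. Each $\eta$-admissible system with $\eta\le\eta_0$ has a distinguished control $p$, with $\|p\|_\infty\le C\eta<1/10$. It is compatible with translating the indices $i$ or $j$ by even integers, and it satisfies the following.*

*(a) Suppose the $\ell_i$ are real for real controls. Then $p$ is real, and with this control all solutions of (11) are bounded for every $k^2\in(-4,0)$.*

*(b) If two systems have the same cells $C_j$ and the same functions $\ell_i$, $i\in C_j$, for $|j|\le N$, then $|p_j-p_j'|\le5^{|j|-N}$.*

*(c) If the cells are fixed and the $\ell_i$ are jointly holomorphic in the control and a further Banach space parameter, then $p\in\ell^\infty$ is holomorphic in that parameter.*

*(d) Suppose the same functions $\ell_i$ are $\eta$-admissible for two partitions, whose cells start at $i_j$ and $i_j'$. If $\max(i_{j-1},i'_{j-1})\le\min(i_j,i_j')$ for all $j$, then the two controls agree.*

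*Proof.* **Step 1: the Riccati equation.** Put $k=\lambda-\lambda^{-1}$. Let $\mathcal A$ be the Banach algebra of even Laurent series $r=\sum_lr_l\lambda^{2l}$ with norm $\|r\|=\sum_l10^{|l|}|r_l|$. It contains $k^2$ and $q=k/\lambda=1-\lambda^{-2}$.

At the start of cell $j$, let $g_j=y/J$ if $j$ is even and $g_j=J/y$ if $j$ is odd. Multiplying out the steps in the cell gives
$$g_{j+1}=\frac{k(m_j+c)g_j+1+k^2d}{(1+k^2a)g_j+kb}.\tag{13}$$
Here $a,b,c,d$ depend on $j$. They are polynomials in $k^2$ and multilinear in the $\ell_i$, with coefficients $0$ or $1$, and each of their monomials contains a minor $\ell_i$. By (12), their norms in $\mathcal A$ are $O(\eta)$.

The model equation $g_{j+1}=k+1/g_j$ has the solution $g_j=\lambda$, the glued Weyl function of the free string. We look for a solution of (13) of the form
$$g_j=\lambda+kr_j=\lambda(1+qr_j),\qquad r_j\in\mathcal A.$$
With $g=g_j$, equation (13) reads $g_{j+1}=km_j+1/g+kR_j$, where
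$$R_j=\frac{(cg+kd)g-(km_jg+1)(kag+b)}{g^2+kg(kag+b)}.$$
Both $g^2$ and $kg$ belong to $\mathcal A$. If $\|r_j\|<1/22$, then $\|qr_j\|<1/2$. So for small $\eta$ the denominator is invertible in $\mathcal A$, and $\|R_j\|=O(\eta)$. Equation (13) becomes
$$r_{j+1}+\lambda^{-2}r_j-p_j=G_j(r,p):=m_j-1-p_j+\frac{\lambda^{-2}q\,r_j^2}{1+qr_j}+R_j.\tag{14}$$

**Step 2: the linear equation.** Let $(G_j)$ be a given bounded sequence in $\mathcal A$. Comparing coefficients in (14) gives
$$r_{j+1,l}+r_{j,l+1}-p_j\delta_{l0}=G_{j,l}.$$
Solve for positive $l$ from the left and for nonpositive $l$ from the right:
$$r_{j,l}=\sum_{s\ge0}(-1)^sG_{j-1-s,\,l+s}\quad(l\ge1),\qquad r_{j,l}=\sum_{s\ge0}(-1)^sG_{j+s,\,l-1-s}\quad(l\le0).$$
The one remaining equation, at $l=0$, determines the control:
$$p_j=r_{j+1,0}+r_{j,1}-G_{j,0}.$$
Iterating the recursion shows that this is the only solution with $\sup_j\|r_j\|<\infty$. It satisfies
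$$\max(\|r_j\|,|p_j|)\le10\sum_i10^{-|i-j|}\|G_i\|.$$
The solution operator thus has norm at most $30$, both in the supremum norm and in the weighted norm $\sup_j5^{-|j|}\|G_j\|$.

**Step 3: contraction.** The function $G_j(r,p)$ is the sum of two terms. The first is
$$e^{p_j}-1-p_j+\frac{\lambda^{-2}qr_j^2}{1+qr_j},$$
which vanishes to second order at $0$. The second is holomorphic and $O(\eta)$ on $\{\|r_j\|<1/22\}\times\mathcal B_j$.

Work on the ball $\sup_j\max(\|r_j\|,|p_j|)\le\delta$, where $\delta\le1/44$. For two points of this ball, put $d_i=\max(\|r_i-r_i'\|,|p_i-p_i'|)$. Cauchy's estimate gives
$$\|G_j(0,0)\|\le C\eta,\qquad\|G_j(r,p)-G_j(r',p')\|\le C(\delta+\eta)\sup_i10^{-|i-j|}d_i .\tag{15}$$
Fix $\delta$, and then $\eta_0$, so that $C(\delta+\eta_0)\le1/60$ and $C\eta_0\le\delta/60$. Then $\|G_j\|\le\delta/30$ on the ball. Composing $G$ with the solution operator gives a $\frac12$-contraction of the ball into itself.

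Hence (14) has a unique solution in the ball, and its size is $O(\eta)$. This defines $p$. Uniqueness gives compatibility with translations. Uniform convergence of the iterates gives (c).

**Step 4: proof of (b).** Let $d_*=\sup_j5^{-|j|}d_j$ for the two solutions. Use (15) for $|j|\le N$, and $\|G_j\|,\|G_j'\|\le\delta/30$ for $|j|>N$. The weighted bound from Step 2 gives $d_*\le d_*/2+2\delta\,5^{-N}$. So $d_*\le5^{-N}$.

**Step 5: proof of (d).** An index lying between the cuts $i_j$ and $i_j'$ belongs to cell $j$ in one partition and to cell $j-1$ in the other. It is thus minor in one of them. The sum of $|\ell_i|$ over these indices is at most $2\eta$.

Transporting $g_j$ from one cut to the other gives
$$g_j'=\frac{(1+k^2a)g_j+kb}{kcg_j+1+k^2d},$$
with new coefficients $a,b,c,d$ of norm $O(\eta)$. As in Step 1, $g_j'=\lambda+kr_j'$ with $r_j'\in\mathcal A$ and $\|r_j'\|=O(\eta)$. After decreasing $\eta_0$, the pair $(r',p)$ lies in the ball of Step 3. It solves (14) for the second partition, so uniqueness gives (d).

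**Step 6: proof of (a).** The iteration preserves reality, so $p_j$ and $r_{j,l}$ are real. Take $\lambda=e^{i\theta}$ with $0<\theta<\pi/2$, so that $k=2i\sin\theta$. Then
$$\operatorname{Re}g_j=\cos\theta-2\sin\theta\sum_lr_{j,l}\sin2l\theta\ \ge\ (1-4\delta)\cos\theta,$$
because $|\sin2l\theta|\le2|l|\cos\theta$. Also $|g_j|\le1+2\delta$.

By (13), some nonzero solution $(y,J)$ has the ratios $g_j$ at the starts of the cells. Since $k$ is imaginary, every step preserves $\operatorname{Re}(y\bar J)$. At the start of cell $j$, this quantity equals $|J|^2\operatorname{Re}g_j$ or $|y|^2\operatorname{Re}g_j$. So the solution is bounded at the starts of the cells, and by (12) it is bounded everywhere.

The pair $(\bar y,-\bar J)$ is a second bounded solution. The determinant of the two is $-2\operatorname{Re}(y\bar J)\ne0$. ∎

If the system has the form (10), part (a) says that $V$ is transparent on $(2-4a_0a_1,\,2)$.

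## 4. Proof of Theorem B

We begin with Krieger's marker argument. Since $T$ has no fixed point, $X$ is covered by clopen sets $O_1,\dots,O_m$ with $O_s\cap TO_s=\emptyset$. Put $A_0=\emptyset$ and
$$A_s=A_{s-1}\cup\big(O_s\setminus(TA_{s-1}\cup T^{-1}A_{s-1})\big).$$
The set $A=A_m$ is clopen and satisfies $A\cap TA=\emptyset$ and $X=T^{-1}A\cup A\cup TA$. So for each $x$, the successive times $n_j$, $j\in\mathbb Z$, at which $T^{n}x\in A$ have gaps $2$ or $3$.

Let $a_0=1$ and $a_1=\sigma$, where $\sigma>0$ is small. For $n=n_j$, define $\psi_{n}=e^{p_{2j}/2}$, and fill in the following gap by
$$\begin{aligned}\psi_{n+1}&=\sigma e^{-p_{2j+1}}\big(e^{-p_{2j}/2}+e^{-p_{2j+2}/2}\big)&&\text{if }n_{j+1}=n+2,\\ \psi_{n+1}=\psi_{n+2}&=\sigma^{1/2}e^{-p_{2j+1}/2}&&\text{if }n_{j+1}=n+3.\end{aligned}$$
Define $\ell_i$ by (10), and take the cells
$$C_{2j}=\{2n_j\},\qquad C_{2j+1}=\{2n_j+1,\dots,2n_{j+1}-1\}.$$

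We check (12). The cell $C_{2j}$ carries the single major term $e^{p_{2j}}$. On $\mathcal B_{2j+1}$ we have $|p_{2j+1}|<1/10$ and $|p_{2j}|,|p_{2j+2}|<1$. There are two cases.

- For a gap of length $2$, the two major terms sum to $e^{p_{2j+1}}$. Their moduli sum to at most $e^{1/10}/\cos\frac12<2$. The minor term is $O(\sigma^2)$.
- For a gap of length $3$, the middle major term equals $e^{p_{2j+1}}$. All other terms are $O(\sigma^{1/2})$.

So for small $\sigma$ the system is $\eta_0$-admissible for every $x$. Insert the control from Proposition 4. The resulting potential $V_x$ is transparent on $(2-4\sigma,2)$. It does not depend on how the $n_j$ are numbered, and the construction commutes with the shift. Hence $V_x(n)=f(T^nx)$, where $f(x):=V_x(0)$.

On $A$ we have $f=2-O(\sigma^{1/2})$, and off $A$ we have $f\le2-c\sigma^{-1/2}$ with $c>0$. So $f$ is nonconstant.

Suppose that $x$ and $x'$ agree on $[-N,N]$, with $N$ large. Since $A$ is clopen, the two systems can be numbered so that they agree for $|j|\le2N/3-C$, with $|n_0|\le3$. The value $f(x)$ is a smooth function of boundedly many $p_j$ with $j$ near $0$. By Proposition 4(b),
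$$|f(x)-f(x')|\le C\,5^{-2N/3}\le Ce^{-N}.$$
Thus $f$ is Lipschitz. ∎

## 5. Proof of Theorem C

### 5.1. A holomorphic family of potentials

Let
$$\beta(t)=e^{-t^2}\frac{\sin\pi t}{\pi t},\qquad P_p(t)=\sum_ip_i\beta(t-i).$$
For $p\in\mathcal B_j$, the function $P_p$ is entire and $P_p(j)=p_j$. It is bounded by an absolute constant on the disc $|t-j|\le4$.

Fix a small $\eta\le\eta_0$. We will take $\Lambda$ large and then $h>0$ small. Set
$$\Theta=\int_{-1/2}^{1/2}e^{\Lambda\cos\pi t}\,dt,\qquad a_0=a_1=h/\Theta.$$
For $s\in\mathbb C$ with $|\operatorname{Im}s|<h$, and $w$ in the open unit ball of complex $\ell^\infty(\mathbb Z)$, define
$$\psi_n=\exp\Big(\tfrac12\cos(\pi s_n)\big(\Lambda+P_p(s_n)\big)+hw_n\Big),\qquad s_n=s+nh.\tag{16}$$
Define $\ell_i$ by (10). Choose a real $s^*$ with $|s-s^*|<h$, and put
$$t_i=s^*+\frac{h}{2}\,i\quad(i\in\mathbb Z),\qquad C_j=\{i:\ j-\tfrac12\le t_i<j+\tfrac12\}.$$

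For $i\in C_j$ and $p\in\mathcal B_j$, we have uniformly
$$\ell_i=\frac h\Theta\exp\Big((-1)^i\cos(\pi t_i)\big(\Lambda+P_p(t_i)\big)\Big)\,\big(1+O_\Lambda(h)\big).$$
The major and minor sums are therefore Riemann sums. Up to $O_\Lambda(h)$, they equal
$$\frac1\Theta\int_{-1/2}^{1/2}\exp\Big(\pm\cos(\pi t)\big(\Lambda+P_p(j+t)\big)\Big)\,dt,$$
with $+$ for major and $-$ for minor. The same holds with absolute values inside the sums and integrals.

As $\Lambda\to\infty$, the probability density $\Theta^{-1}e^{\Lambda\cos\pi t}$ concentrates at $0$. So the major integral tends uniformly to $e^{p_j}$, and its absolute version tends to $|e^{p_j}|<2$. The absolute minor integral is $O(1/\Theta)$. Hence the system is $\eta$-admissible for large $\Lambda$ and all sufficiently small $h$.

Since $\alpha$ is irrational, we can choose such an $h$ with
$$h\equiv2d\alpha\pmod2\qquad\text{for some integer }d\ge1.$$

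Let $p(s,w)$ be the control from Proposition 4. Two choices of $s^*$ move the cuts by at most five indices, while the cells have length about $2/h$. By part (d), $p(s,w)$ does not depend on $s^*$. By part (c), it is holomorphic.

Let $v(s,w)$ be the resulting value of $V(0)$ in (10). It is holomorphic and real for real arguments. By (16), $|v|=O_\Lambda(h)$, so we may assume $\sup|v|<\varepsilon$. Compatibility with translations gives
$$v(s+2,w)=v(s,w),\qquad V(n)=v\big(s+nh,(w_{m+n})_m\big).\tag{17}$$
For real $s$ and $w$, this potential is transparent on $(2-4h^2/\Theta^2,\,2)$.

Two more properties will be needed. First, suppose $w_n=w_n'$ for $|n|\le N$. By periodicity we may take $0\le\operatorname{Re}s\le2$. The two systems then agree for $|j|\le hN-C$. Proposition 4(b) and the decay of $\beta$ give
$$|v(s,w)-v(s,w')|\le Ce^{-cN}.\tag{18}$$

Second, for real parameters, $V$ determines $\psi$ up to a constant factor. Indeed, $\psi$ solves (1) at $E=2$ and is bounded above and away from zero. An independent solution $u$ satisfies
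$$\frac{u_{n+1}}{\psi_{n+1}}-\frac{u_n}{\psi_n}=\frac{c'}{\psi_n\psi_{n+1}}$$
with $c'\ne0$, so it is unbounded.

### 5.2. The rotation

Take $f(x)=v(2dx,0)$. This function is real-analytic and $1$-periodic. By (17), it generates the potentials above with $w=0$.

If $f$ were constant, $\psi$ would be proportional to its own shift. Being positive and bounded on $\mathbb Z$, it would be constant. But by (16), $\log\psi_n$ takes values within $O(1)$ of both $\Lambda/2$ and $-\Lambda/2$. This proves (b).

### 5.3. The skew-shift

The second coordinate of $T^n(x,y)$ is $y_n=y+nx+\binom n2\alpha$. Put
$$w_n(x,y)=\tfrac14\cos2\pi y_n,\qquad f(x,y)=v\big(2dx,\,w(x,y)\big).$$
By (17), all the potentials $V_{(x,y)}$ are transparent on the same interval.

*Regularity.* Define $f_N$ in the same way, but with $w_n$ replaced by $0$ for $|n|>N$. For a small $c_1>0$, the function $f_N$ is holomorphic on
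$$|\operatorname{Im}x|,\ |\operatorname{Im}y|<c_1/(N+1).$$
By (18), $f_N\to f$ uniformly on the real torus, and $|f_N-f_{N-1}|\le Ce^{-cN}$ on this complex domain. Cauchy's estimates then bound each derivative of $f$ of order $m$ by
$$C\,m!\sum_{N\ge0}e^{-cN}\Big(\frac{N+1}{c_1}\Big)^m\le C_1^{m+1}(m!)^2.$$
So $f$ is $C^\infty$ and of Gevrey class $2$.

*Injectivity in $y$.* Suppose $V_{(x,y)}=V_{(x,y')}$. Let $w,w'$ and $p,p'$ be the corresponding parameters and controls, and put $e=w-w'$. The two sequences $\psi$ are proportional, so
$$he_n+\tfrac12\cos(\pi s_n)P_{p-p'}(s_n)\quad\text{is independent of }n.\tag{19}$$
The control is holomorphic and bounded by $C\eta$ on $\|w\|_\infty<1$. Cauchy's estimate gives $\|p-p'\|_\infty\le C\eta\|e\|_\infty$. The derivative of $\cos(\pi t)P_{p-p'}(t)$ is bounded on $\mathbb R$ by $C\|p-p'\|_\infty$. Taking differences in (19) and dividing by $h$, we obtain
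$$\sup_n|e_{n+1}-e_n|\le C_2\,\eta\,\|e\|_\infty.$$
The constant $C_2$ is absolute, so we may assume that $\eta$ was chosen with $C_2\eta<2$.

On the other hand,
$$e_n=\tfrac12\sin\big(\pi(y'-y)\big)\,\sin\big(2\pi y_n+\pi(y'-y)\big).$$
The skew-shift is minimal, so the pairs $(y_n,y_{n+1})$ are dense in the torus. Hence $\sup_n|e_{n+1}-e_n|=2\|e\|_\infty$. It follows that $e=0$, and so $y=y'$ modulo $1$. This proves (a). ∎
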